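# Robustness Implies Privacy at a Square-Root Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the worst-case number of samples needed to make a robust estimator approximately differentially private. Suppose a $D$-dimensional parameter can be estimated in some norm from $m$ samples, an $\eta$-fraction of which are corrupted. The known black-box reductions give a private estimator with about $m+D/(\eta\varepsilon)$ samples. We show that about
$$m+\frac1\varepsilon\min\Big\{\sqrt{\frac{mD}{\eta}},\ \frac D\eta\Big\}$$
samples suffice, in every norm and with no bound on the parameter. The error grows by a factor of three, and the estimator stays robust. The privacy term is optimal for all $m$ and $D$ and all $\eta$ below an absolute constant. As a consequence, a covariance matrix can be estimated in spectral norm from $\widetilde O(d^{3/2})$ samples, privately and with a constant fraction of corruptions. Earlier estimators with both properties used $\Omega(d^2)$ samples.

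## 1 Introduction

We are given samples from an unknown member $P$ of a known family, and wish to estimate a parameter $\theta(P)\in\mathbb R^D$ in a prescribed norm $\|\cdot\|$. Two requirements limit how much the estimate may depend on individual samples.

*Robustness:* the estimate should remain accurate after an adversary replaces an $\eta$-fraction of the samples.

*Privacy:* on every dataset, replacing one sample should barely change the distribution of the estimate [DMNS06].

Hopkins, Kamath, Majid and Narayanan [HKMN23], and independently Asi, Ullman and Zakynthinou [AUZ23], showed that the first property can be converted into the second. Their reduction costs about $D/(\eta\varepsilon)$ samples, which packing arguments show to be necessary under pure differential privacy. Their versions for approximate privacy remove the need for a bounded parameter space, but are still linear in $D$.

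Under approximate privacy this is often far from the truth. For covariance estimation in spectral norm the reduction needs $d^2$ samples, whereas specialized, non-robust algorithms need $d^{3/2}$ [KLSU19, BHS23]. For a Gaussian mean in $\ell_\infty$ it needs $d$, whereas about $\sqrt d$ suffice. The older sample-and-aggregate method [NRS07] does achieve $\sqrt D$. However, it multiplies this by the entire non-private sample size, and it gains nothing from robustness. We find the true price.

*An optimal reduction from private to robust estimation:* For constant $\eta$ and $m\le D$, the price is the geometric mean $\sqrt{mD}/\varepsilon$. Both square-root savings above are instances of this bound.

*A reduction by convex optimization:* The reduction does not sample from the exponential mechanism. It runs a noisy gradient method on a convex surrogate of the score used in [HKMN23], and it takes polynomial time whenever linear functions can be optimized against that score.

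### 1.1 Results

Write $d_H$ for Hamming distance. An *$\eta$-corrupted sample* consists of $n$ i.i.d. points, of which an adversary who sees them all has replaced at most $\eta n$.

**Definition 1.1 (Differential privacy).** A mechanism $M$ is $(\varepsilon,\delta)$-DP if $\Pr[M(X)\in E]\le e^\varepsilon\Pr[M(X')\in E]+\delta$ for all events $E$ and all datasets with $d_H(X,X')=1$.

**Definition 1.2 (Robust estimator).** A map $\hat\theta:\mathcal X^m\to\mathbb R^D$ is *$(m,k,\alpha)$-robust* if the following holds for every $P$ in the family. With probability at least $0.99$ over $S\sim P^m$, every $S'$ with $d_H(S,S')<k$ satisfies $\|\hat\theta(S')-\theta(P)\|\le\alpha$.

Here $k\ge1$ is an integer, and $\eta=k/m$ is the tolerated fraction. Nothing is assumed about $\hat\theta$ on other inputs. Throughout, we write
$$\omega(x)=\min\{\sqrt x,\,x\}.$$

#### 1.1.1 The Optimal Reduction

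**Theorem 1.3 (Robustness to privacy).** Consider any estimation problem, in any norm on $\mathbb R^D$, that has an $(m,k,\alpha)$-robust estimator. Let $\varepsilon\in(0,1]$, $\beta,\delta\in(0,1/2)$ and $L=\log(2D/\beta)$. Suppose that, for an absolute constant $C$,
$$n\ \ge\ Cm\left(L+\frac{L^2\sqrt{\log(1/\delta)}}{\varepsilon}\,\omega\Big(\frac Dk\Big)+\frac{\log(1/\delta)}{\varepsilon k}\right).$$
Then there is an $(\varepsilon,\delta)$-DP estimator that, given a $\frac{k}{200m}$-corrupted sample of size $n$, has error at most $3\alpha$ with probability at least $1-\beta$.

**Theorem 1.4 (Lower bound).** Let $m\ge1000k$, $\varepsilon\in(0,1]$, $\delta\le\varepsilon/\sqrt D$ and $A>0$. There is a problem in Euclidean $\mathbb R^D$ that has an $(m,k,1)$-robust estimator, but on which every $(\varepsilon,\delta)$-DP estimator with error at most $A$ with probability $0.9$ needs
$$n\ \ge\ c\,\frac{m}{A\varepsilon}\,\omega\Big(\frac Dk\Big)$$
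samples, even without corruptions. Here $c>0$ is absolute. The same holds for the spectral norm on $d\times d$ matrices, with $D=d^2$, when $k\le d$.

| Method | Samples | Spectral covariance ($m,k\asymp d$, $D\asymp d^2$) |
|---|---|---|
| Sample-and-aggregate, Euclidean norm [NRS07, TCKMS22] | $m\sqrt D/\varepsilon$ | $d^2/\varepsilon$ |
| [HKMN23, AUZ23] | $m+mD/(k\varepsilon)$ | $d^2/\varepsilon$ |
| Theorem 1.3 | $m+m\,\omega(D/k)/\varepsilon$ | $d^{3/2}/\varepsilon$ |

*Table 1: Generic bounds, without logarithmic factors. The last column substitutes the parameters of covariance estimation into each bound.*

For $k\ge D$ we recover the earlier rate, and Theorem 1.4 shows that approximate privacy cannot improve it. For $k\le D$ the answer is $(m/\varepsilon)\sqrt{D/k}$. At $k=\sqrt D$ this improves on both earlier methods by a factor $D^{1/4}$. The lower bound concerns the worst problem with the given parameters, and particular problems can be easier.

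Theorem 1.3 is information-theoretic. Its polynomial-time counterpart, which needs an optimization oracle for the score, is Theorem 5.2.

#### 1.1.2 Covariances and Higher Moments

Below, $\widetilde O$ hides factors polylogarithmic in $d$, $1/\alpha$, $1/\beta$ and $\log 2\kappa$. Both estimators are $(\varepsilon,\delta)$-DP, succeed with probability $1-\beta$, and tolerate an $\Omega(\alpha^2)$-fraction of corruptions, for $\alpha\in(0,1)$.

**Corollary 1.5 (Covariance).** Let $P$ have mean zero and covariance $\Sigma$, with $I\preceq\Sigma\preceq\kappa I$ and $\mathbf E\langle x,v\rangle^4\le O(1)\cdot(v^\top\Sigma v)^2$ for all $v$. One can find $\hat\Sigma$ with $(1-\alpha)\Sigma\preceq\hat\Sigma\preceq(1+\alpha)\Sigma$ from
$$n=\widetilde O\left(\frac{d^{3/2}\sqrt{\log(2\kappa)\log(1/\delta)}}{\alpha^2\varepsilon}\right)\quad\text{samples.}$$

The exponent $3/2$ is optimal even for uncorrupted Gaussians [KMS22, Nar25]. The estimators we know of that are private and tolerate a constant fraction of corruptions use $\Omega(d^2)$ samples [LKO22, KMV22, HKMN23]. Ours is not efficient. Statistical query lower bounds suggest that efficient robust estimators need nearly $d^2$ samples [DKS17].

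**Corollary 1.6 (Moment tensors).** Fix a constant integer $r\ge1$, and suppose $\mathbf E\langle x,v\rangle^{2r}\le1$ for all unit $v\in\mathbb R^d$. One can estimate $\mathbf E\,x^{\otimes r}$ to error $\alpha$ in the norm $\max_{|v|=1}|\langle\,\cdot\,,v^{\otimes r}\rangle|$ from
$$n=\widetilde O\left(\frac{d^{(r+1)/2}\sqrt{\log(1/\delta)}+\log(1/\delta)}{\alpha^2\varepsilon}\right)\quad\text{samples.}$$

The earlier reductions give $d^r$ in place of $d^{(r+1)/2}$.

### 1.2 Related Work

*Robust and private estimation:* The connection goes back to Dwork and Lei [DL09]. Our starting point is the inverse sensitivity score [AD20], applied to a robust estimator as in [HKMN23, AUZ23]. Strong convexity was used to stabilize specific convex relaxations in [KMV22, CCD+23], and Lemma 4.2 applies that idea to an arbitrary score. Iverson et al. [IKMS26] study how far corruptions must move an accurate Gaussian mean estimator. Gaucher et al. [GLSUZ26] prove a geometric-mean lower bound for one specific problem, Gaussian mean estimation with unknown covariance.

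*Black-box evaluation:* For $k=1$ our hypothesis involves no robustness, and the bound is that of sample-and-aggregate. Steinke and Steinke [SS26] study the query cost of privatizing real-valued black-box statistics. Afzali, Ashtiani and Smith [AAS26] study black-box functions with high-dimensional outputs. Our subject is the number of samples that robustness saves.

*Private optimization:* Talwar, Thakurta and Zhang [TTZ14] obtained Gaussian-width bounds from mirror descent, given a suitable strongly convex potential. We use a Gaussian-smoothed potential from online learning instead [RSS12, ALST14]. Moreau smoothing is used in private optimization in [BFTT19]. Repeatedly shrinking a confidence ball follows [KLSU19]. Our lower bound is a fingerprinting argument in the style of [BUV14, KLSU19].

## 2 Techniques

### 2.1 Stable Gradients from a Robust Estimator

Suppose $\theta$ is known to lie in the unit ball, and split the data into $N$ blocks of size $m$. In sample-and-aggregate, one sample can move the estimate of its block across the whole ball. We want robustness to reduce this sensitivity on all inputs, including those where the estimator has no guarantee.

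For a single linear functional $z$, Lipschitz extension gives an estimate $q_S(z)$ of $\langle z,\theta\rangle$ with sensitivity $O(1/k)$. We obtain these estimates for all $z$ at once as the convex conjugate of the inverse sensitivity score. From them we build a smooth convex function $\ell_S(c)$ that acts as a surrogate for $\|c-\theta\|$.

Two smooth convex functions that are uniformly $O(1/k)$-close have gradients that are $O(1/\sqrt k)$-close. So the gradient averaged over blocks has Euclidean sensitivity $O(1/(N\sqrt k))$, in any dimension. A standard Gaussian vector has length about $\sqrt D$, which suggests $N\approx\sqrt{D/k}/\varepsilon$. A further Gaussian smoothing gives a second sensitivity bound, about $\sqrt D/(Nk)$, which is better when $k>D$.

### 2.2 Arbitrary Norms

A general norm may be very far from every Euclidean norm. Fortunately, the noise enters our analysis in only two places. It misleads the optimizer, at a cost given by its dual norm. It also appears in the output, at a cost given by its primal norm. A classical theorem of convex geometry provides an inner product for which both costs are $O(\sqrt{D\log D})$.

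### 2.3 Why the Square Root Is Optimal

In the hard problem only $\Theta(k)$ of $m$ samples carry information, and each of these equals $\theta$ plus Gaussian noise. We make the noise as large as a robust estimator can tolerate. For $k\le D$, fingerprinting then shows that a private estimator needs $\sqrt{kD}/\varepsilon$ informative samples.

## 3 Preliminaries

The letters $C,c$ denote positive absolute constants. We write $B(x,R)$ for the closed $\|\cdot\|$-ball, and we suppress questions of measurability. Given an inner product with norm $|\cdot|$, let $\|z\|_*=\max_{\|u\|\le1}\langle z,u\rangle$, and let $G$ be a standard Gaussian vector for that inner product.

**Fact 3.1** ([FT79]; [Pis89, Chapters 2 and 3]). For every norm on $\mathbb R^D$ there is an inner product with $\mathbf E\|G\|\cdot\mathbf E\|G\|_*\le CD\log(2D)$.

Rescaling the inner product multiplies one factor and divides the other by the same amount. We may therefore assume
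$$\mathbf E\|G\|=\mathbf E\|G\|_*=\Gamma,\qquad\Gamma^2\le CD\log(2D).$$
Put $\Lambda=\sqrt{\pi/2}\,\Gamma$. For $x\neq0$ we have $\Gamma\ge\mathbf E|\langle G,x\rangle|/\|x\|=\sqrt{2/\pi}\,|x|/\|x\|$. By symmetry and duality,
$$\Lambda^{-1}|x|\le\|x\|\le\Lambda|x|,\qquad\Lambda^{-1}|x|\le\|x\|_*\le\Lambda|x|.\tag{1}$$
In particular $\Lambda\ge1$.

**Fact 3.2 (Gaussian concentration).** If $f$ is $\lambda$-Lipschitz for $|\cdot|$, then $\mathbf Ee^{t(f(G)-\mathbf Ef(G))}\le e^{t^2\lambda^2/2}$ for all real $t$.

**Fact 3.3 (Concentrated DP [BS16]).** If $f$ has Euclidean sensitivity $\Delta$, then releasing $f(X)+\sigma G$ is $\Delta^2/(2\sigma^2)$-zCDP. The zCDP parameters add under adaptive composition. Every $\rho$-zCDP mechanism is $(\rho+2\sqrt{\rho\log(1/\delta)},\delta)$-DP.

We split a dataset of size $n\ge m$ into $N=\lfloor n/m\rfloor$ fixed disjoint blocks $S_1,\dots,S_N$ of size $m$, and discard the remainder.

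**Definition 3.4 (Scores).** A *score with tolerance $k$* assigns a number $s_S(u)\in[0,1]$ to each block $S$ and point $u\in\mathbb R^D$, such that $|s_S(u)-s_{S'}(u)|\le d_H(S,S')/k$. Let $\mathcal B\subseteq\mathbb R^D$ be nonempty.

- A block has *defect* $e\in[0,1]$ for $\mathcal B$ if some $u\in\mathcal B$ has $s_S(u)\le e$, and every $u\notin\mathcal B$ has $s_S(u)\ge1-e$.
- A dataset is *good for $\mathcal B$* if its blocks have defects whose average is at most $0.03$.
- The score is *accurate for $(P,\mathcal B)$* if $S\sim P^m$ has defect $0$ with probability at least $0.99$.

Every block has defect $1$. A dataset that is good for $\mathcal B$ is also good for every superset of $\mathcal B$.

An estimator $\hat\theta$ defines the *inverse sensitivity score*
$$s_S(u)=\min\Big\{1,\ \tfrac1k\inf\{d_H(S,S'):\hat\theta(S')=u\}\Big\},\tag{2}$$
which has tolerance $k$. If $\hat\theta(S')\in\mathcal B$ whenever $d_H(S,S')<k$, then $S$ has defect $0$. So the score of an $(m,k,\alpha)$-robust estimator is accurate for $(P,B(\theta(P),\alpha))$.

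**Lemma 3.5.** Suppose the score is accurate for $(P,\mathcal B)$ and $N\ge300\log(4/\beta)$. With probability at least $1-\beta/4$ over $n$ samples from $P$, every $\frac k{200m}$-corruption of them is good for $\mathcal B$.

*Proof.* By a Chernoff bound, with probability at least $1-e^{-N/300}$ all but $0.02N$ clean blocks have defect $0$. Replacing $t$ points in such a block gives defect $\min\{1,t/k\}$. At most $kn/(200m)\le kN/100$ points are replaced in total. So the defects sum to at most $0.02N+0.01N$. ∎

## 4 A General Private Refinement Algorithm

The main step shrinks a ball that is known to contain the parameter.

**Theorem 4.1.** Fix a score with tolerance $k$, a ball $B(c_0,R)$, and numbers $\alpha>0$ and $\beta\in(0,1)$. There is an algorithm on $N$ blocks that is $\rho$-zCDP with
$$\rho\le C\,\frac{\omega(\Gamma^2/k)^2\log(3/\beta)}{N^2}$$
and has the following guarantee. If $\theta\in B(c_0,R)$ and the dataset is good for $B(\theta,\alpha)$, then with probability at least $1-\beta$ the output is within $2\alpha+R/4$ of $\theta$.

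By the change of variables $u\mapsto(u-c_0)/R$, which replaces $\alpha$ by $\alpha/R$, we assume $c_0=0$ and $R=1$.

### 4.1 The Surrogate and its Properties

For a block $S$ define
$$q_S(z)=\sup_{\|u\|\le1+\alpha}\{\langle z,u\rangle-2s_S(u)\},$$
$$F_{S,c}(z)=\langle z,c\rangle-q_S(z)-\tfrac12|z|^2,\qquad\ell_S(c)=\max_{\|z\|_*\le1}F_{S,c}(z).$$
The function $q_S$ is finite and convex, whatever the score is. Hence $F_{S,c}$ is $1$-strongly concave. It has a unique maximizer $y=y_S(c)$ on the dual unit ball, and
$$F_{S,c}(y)\ge F_{S,c}(z)+\tfrac12|z-y|^2\qquad\text{whenever }\|z\|_*\le1.\tag{3}$$
As the conjugate of a strongly convex function, $\ell_S$ is differentiable, with $\nabla\ell_S=y_S$.

Let $\tau=1/(100\Gamma)$. The algorithm sees the data only through
$$g(c)=\frac1N\sum_{j=1}^N\mathbf E\,y_{S_j}(c+\tau G).$$

#### 4.1.1 Sensitivity

**Lemma 4.2.** For every $c$, replacing one sample changes $g(c)$ in Euclidean norm by at most
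$$\Delta=\frac1N\min\Big\{\frac2{\sqrt k},\ \frac{200\,\Gamma}k\Big\}.$$

*Proof.* One block $S$ changes to a neighbor $S'$. Then $|q_S-q_{S'}|\le2/k$ everywhere, and so $|\ell_S-\ell_{S'}|\le2/k$ everywhere.

Fix any point $c'$, and let $y=y_S(c')$ and $y'=y_{S'}(c')$. Apply (3) to $S$ with $z=y'$, and to $S'$ with $z=y$. Adding the two inequalities gives
$$|y-y'|^2\le(q_{S'}-q_S)(y)-(q_{S'}-q_S)(y')\le4/k.$$
Averaging over $c'=c+\tau G$ proves the first bound.

For the second, Gaussian integration by parts gives $\mathbf E\,y_S(c+\tau G)=\tau^{-1}\mathbf E[\ell_S(c+\tau G)\,G]$. The inner product of this vector with any unit vector $v$ therefore changes by at most $\tau^{-1}(2/k)\,\mathbf E|\langle G,v\rangle|\le200\Gamma/k$. ∎

#### 4.1.2 Accuracy

The next lemma bounds the error after one gradient step by a quantity that an online learner can control.

**Lemma 4.3.** Suppose $\|\theta\|\le1$ and the dataset is good for $B(\theta,\alpha)$. Then for every $c$,
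$$\|c-g(c)-\theta\|\le\langle g(c),c-\theta\rangle-|g(c)|^2+2\alpha+0.14.$$

*Proof.* Let $S$ have defect $e$. We first show that
$$|q_S(z)-\langle z,\theta\rangle|\le\alpha+2e\qquad\text{whenever }\|z\|_*\le1.\tag{4}$$
Some $u\in B(\theta,\alpha)$ has $s_S(u)\le e$. This point satisfies $\|u\|\le1+\alpha$, which gives the lower bound on $q_S(z)$. For the upper bound, take any $u$ with $\|u\|\le1+\alpha$. If $u\in B(\theta,\alpha)$, then $\langle z,u-\theta\rangle-2s_S(u)\le\alpha$. Otherwise this expression is at most $(2+\alpha)-2(1-e)=\alpha+2e$.

Now let $y=y_S(c')$ and $\|z\|_*\le1$. Expanding (3) gives
$$\langle z-y,c'\rangle+|y|^2-\langle z,y\rangle\le q_S(z)-q_S(y).$$
By (4), the right side is at most $\langle z-y,\theta\rangle+2\alpha+4e$. Rearranging and taking the supremum over $z$, we obtain
$$\|c'-y-\theta\|+|y|^2\le\langle y,c'-\theta\rangle+2\alpha+4e.$$
Put $c'=c+\tau G$. Since $\|y\|_*\le1$,
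$$\|c-y-\theta\|+|y|^2\le\langle y,c-\theta\rangle+2\alpha+4e+2\tau\|G\|.$$
The left side is convex in $y$, and the right side is affine in $y$. Average over $G$ and over the blocks, and apply Jensen's inequality. The last two terms contribute at most $4(0.03)+2\tau\Gamma=0.14$. ∎

### 4.2 The Algorithm

Let $T=\lceil10^4\,\Gamma^4\log(3/\beta)\rceil$. For $0\le t\le T$ define the data-independent potential
$$\Psi_t(Y)=\mathbf E\,\big\|Y+\Gamma\sqrt{T-t}\;G\big\|_*.$$
Start from $Y_0=0$. For $t=1,\dots,T$, draw a fresh standard Gaussian $G_t$ and set
$$c_t=-\nabla\Psi_{t-1}(Y_{t-1}),\qquad g_t=g(c_t),\qquad\tilde g_t=g_t+\Gamma G_t,\qquad Y_t=Y_{t-1}+\tilde g_t.$$
Output
$$\bar\theta=\frac1T\sum_{t=1}^T(c_t-\tilde g_t).$$

### 4.3 Proof of Theorem 4.1

*Privacy.* Each $c_t$ is a function of $\tilde g_1,\dots,\tilde g_{t-1}$, and the output is a function of all the $\tilde g_t$. By Lemma 4.2 and Fact 3.3, the algorithm is $T\Delta^2/(2\Gamma^2)$-zCDP. Since $T\le C\Gamma^4\log(3/\beta)$ and $\Gamma\Delta\le200\,\omega(\Gamma^2/k)/N$, this is the claimed bound.

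*Accuracy.* We first check that $\Psi_{t-1}$ is $1$-smooth. Write $h=\|\cdot\|_*$ and $\sigma=\Gamma\sqrt{T-t+1}\ge\Gamma$. By (1), $|\nabla h|\le\Lambda$ almost everywhere. For unit vectors $u,v$, differentiating the Gaussian density gives
$$\langle u,\nabla^2\Psi_{t-1}(Y)v\rangle=\sigma^{-1}\mathbf E\big[\langle\nabla h(Y+\sigma G),u\rangle\langle G,v\rangle\big]\le\sigma^{-1}\Lambda\sqrt{2/\pi}\le1.$$
Consequently,
$$\Psi_{t-1}(Y_{t-1}+g_t)\le\Psi_{t-1}(Y_{t-1})-\langle c_t,g_t\rangle+\tfrac12|g_t|^2.\tag{5}$$

Let $Z_t=\Psi_t(Y_t)-\Psi_{t-1}(Y_{t-1}+g_t)$. Given the past, $Z_t$ has mean zero, because $G_t+\sqrt{T-t}\,G$ has the law of $\sqrt{T-t+1}\,G$. It is also a $\Lambda\Gamma$-Lipschitz function of $G_t$. Summing (5) and using $\Psi_0(0)=\Gamma^2\sqrt T$, we get
$$\|Y_T\|_*\le\Gamma^2\sqrt T+\sum_tZ_t-\sum_t\langle c_t,g_t\rangle+\tfrac12\sum_t|g_t|^2.$$
Put $W=\sum_tG_t$. Since $\|\theta\|\le1$,
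$$\|Y_T\|_*\ge-\langle\theta,Y_T\rangle=-\sum_t\langle\theta,g_t\rangle-\Gamma\langle\theta,W\rangle.$$
Combining these two inequalities gives
$$\sum_t\big(\langle g_t,c_t-\theta\rangle-|g_t|^2\big)\le\Gamma^2\sqrt T+\sum_tZ_t+\Gamma\langle\theta,W\rangle.$$
By the triangle inequality and Lemma 4.3,
$$\|\bar\theta-\theta\|\le2\alpha+0.14+\frac1T\Big(\Gamma^2\sqrt T+\sum_tZ_t+\Gamma\langle\theta,W\rangle+\Gamma\|W\|\Big).$$

Consider the three centered variables $\sum_tZ_t$, $\Gamma\langle\theta,W\rangle$ and $\Gamma\|W\|-\Gamma^2\sqrt T$. By (1) and Fact 3.2, applied conditionally for the first, each is subgaussian with variance proxy $T\Lambda^2\Gamma^2=\frac\pi2T\Gamma^4$. With probability at least $1-\beta$, all three are at most $\Gamma^2\sqrt{\pi T\log(3/\beta)}$. On this event,
$$\|\bar\theta-\theta\|\le2\alpha+0.14+\frac{\Gamma^2\big(2+3\sqrt{\pi\log(3/\beta)}\big)}{\sqrt T}\le2\alpha+0.22.\tag{6}$$
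This proves the theorem. ∎

## 5 From Robust Estimators to Private Ones

### 5.1 A Coarse Estimate

To find a starting ball, we release one cell of a random grid by the propose-test-release method of [DL09].

**Lemma 5.1.** Suppose $Nk\ge C\log(1/(\beta\delta))/\varepsilon$. There is an $(\varepsilon/2,\delta/2)$-DP algorithm with the following guarantee. If the dataset is good for $B(\theta,\alpha)$, then with probability at least $1-\beta/2$ it outputs a point within $4D^2\alpha/\beta$ of $\theta$.

*Proof.* By Auerbach's lemma there are coordinates in which $\|x\|_\infty\le\|x\|\le D\|x\|_\infty$. Partition $\mathbb R^D$ into cubes of side $8D\alpha/\beta$, with a uniformly random shift. Give each cube $Q$ the value
$$f(Q)=k\sum_{j=1}^N\inf_{u\in Q}s_{S_j}(u),$$
which has sensitivity $1$. Define
$$\mathrm{gap}=\max\Big\{0,\ \sup_Q\Big(\inf_{Q'\ne Q}f(Q')-f(Q)\Big)\Big\},$$
which has sensitivity $2$. If the gap is positive, then $f$ has a unique minimizer, which we call the winner. Output the center of the winner if there is one and
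$$\mathrm{gap}+\mathrm{Lap}(4/\varepsilon)>2+(4/\varepsilon)\log(1/\delta).$$
Otherwise output $\bot$.

If two neighboring datasets have the same winner, the Laplace mechanism gives $\varepsilon/2$-indistinguishability. If they do not, both gaps are at most $2$, so each dataset produces $\bot$ with probability at least $1-\delta/2$. This proves privacy.

The ball $B(\theta,\alpha)$ lies in an axis-parallel cube of side $2\alpha$. So it lies inside a single cell $Q^*$ with probability at least $1-\beta/4$. In that case $f(Q^*)\le0.03Nk$, while every other cell has value at least $0.97Nk$. The test then passes with probability at least $1-\beta/4$. The center of $Q^*$ is within $D\cdot4D\alpha/\beta$ of $\theta$. ∎

### 5.2 Proof of Theorem 1.3

Use the score (2). By Lemma 3.5, the corrupted dataset is good for $B(\theta,\alpha)$ with probability at least $1-\beta/4$. Run Lemma 5.1, and stop if it returns $\bot$. Its hypothesis on $Nk$ holds because $\omega(D/k)\ge1/k$.

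Let $R_0=4D^2\alpha/\beta$, $R_{i+1}=2\alpha+R_i/4$ and $J=\lceil\log_4(3R_0/\alpha)\rceil=O(L)$. Apply Theorem 4.1 $J$ times to the same data, each time with failure probability $\beta/(4J)$. The $i$th application uses the ball of radius $R_{i-1}$ around the previous output. With probability at least $1-\beta$ overall, the final error is at most
$$R_J\le\tfrac83\alpha+4^{-J}R_0\le3\alpha.$$

We have $\omega(\Gamma^2/k)\le C\log(2D)\,\omega(D/k)$. So the $J$ applications together are $\rho$-zCDP with
$$\rho\le C\,\frac{L^4\,\omega(D/k)^2}{N^2}\le\frac{\varepsilon^2}{50\log(2/\delta)},$$
where the last step uses the assumption on $n$. By Fact 3.3 they are $(\varepsilon/2,\delta/2)$-DP. Composing with Lemma 5.1 completes the proof. ∎

### 5.3 Efficient Computability

Here we allow exact real arithmetic and Gaussian sampling.

**Theorem 5.2.** Suppose $\|\theta(P)\|\le R_0$ for all $P$, where $R_0\ge\alpha$. Suppose a score with tolerance $k$ is accurate for every $(P,B(\theta(P),\alpha))$, and an inner product with $\mathbf E\|G\|=\mathbf E\|G\|_*=\Gamma$ is given. Assume that the norm, and the quantity
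$$\sup_{u\in B}\{\langle z,u\rangle-s_S(u)\}\qquad\text{for any block $S$, ball $B$ and vector $z$,}$$
can be computed to additive error $\zeta$ in time polynomial in the input size and $\log(1/\zeta)$. Put $J=\lceil\log_4(3R_0/\alpha)\rceil$. Then the conclusion of Theorem 1.3 holds for
$$n\ge Cm\Big(\log\frac1\beta+\frac{\omega(\Gamma^2/k)}\varepsilon\sqrt{J\log(J/\beta)\log(1/\delta)}\Big),$$
and the running time is polynomial in the input size, $\Gamma$, $J$ and $\log(1/(\beta\delta))$.

*Proof.* Run the $J$ refinements of Section 5.2, starting from $B(0,R_0)$. We must compute $c_t$ and $g_t$.

The hypothesis evaluates $q_S$. By (1), both unit balls lie between Euclidean balls of radii $1/\Lambda$ and $\Lambda$. So the ellipsoid method [GLS88] evaluates $\|\cdot\|_*$ and maximizes $F_{S,c}$ over the dual ball to any required precision. By (3), this approximates $y_S(c)$.

The vector $g(c)$ is an expectation of vectors of length at most $\Lambda$. Also, with $\sigma$ as in Section 4.3,
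$$\nabla\Psi_{t-1}(Y)=\sigma^{-1}\mathbf E\big[(\|Y+\sigma G\|_*-\|Y\|_*)\,G\big],$$
where the integrand divided by $\sigma$ has second moment at most $\operatorname{poly}(D,\Lambda)$. Sampling, with coordinatewise median-of-means, estimates both vectors to Euclidean error $\zeta=\min\{\Delta,c/\Gamma\}$ in polynomial time. We make the probability that any of the $2JT$ estimates fails at most $\beta\delta/10$.

Consider an idealized algorithm that projects each estimate of $g(c)$ onto the Euclidean $\zeta$-ball around the true value. For each fixing of the sampling coins, its queries have sensitivity at most $3\Delta$. It is therefore $(\varepsilon/2,\delta/2)$-DP, as before. The real algorithm is within total variation distance $\delta/10$ of it on every input, so the real algorithm is $(\varepsilon,\delta)$-DP.

Finally, $c_t$, $g_t$ and $\theta$ have Euclidean length $O(\Gamma)$ in the normalized coordinates. So errors of size $\zeta$ change Lemma 4.3 and inequality (5) by $O(\Gamma\zeta)$. For small enough $c$, this fits in the slack between $0.22$ in (6) and $1/4$. ∎

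For a score with $k+1$ levels whose sublevel sets are given by semidefinite programs, the required oracle solves one convex program per level. This is the form that sum-of-squares scores take in [HKMN23]. No sampling from convex bodies and no volume estimation are needed.

## 6 Estimating Covariances and Higher Moments

### 6.1 Robust Estimators

We use a standard median-of-means construction (compare [Dep20]). Split a block into $h=\lceil C_rd\rceil$ groups of size $b$. Let $M_i(v)$ be the average of $\langle x,v\rangle^r$ over group $i$. Say that group $i$ *disagrees with $U$ at $v$* if
$$|M_i(v)-\langle U,v^{\otimes r}\rangle|>\alpha|v|^r\qquad\text{(tensor case)},$$
$$|M_i(v)-v^\top Uv|>\alpha\,v^\top Uv\qquad\text{(covariance case, $r=2$)}.$$
The estimator returns any symmetric $U$, positive semidefinite in the covariance case, such that at most $h/4$ groups disagree with $U$ at each $v$. It returns $0$ if there is none.

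Take $b=O(1/\alpha^2)$ large enough. By Chebyshev's inequality, a group disagrees with the true parameter at a fixed $v$ with probability at most $0.01$. After squaring, this event is one polynomial inequality of degree $2r$ in $v\in\mathbb R^d$. So these events form a class of VC dimension $O_r(d)$ [War68]. By uniform convergence, with probability $0.99$ at most $h/8$ groups disagree with the truth at each $v$, for all $v$ simultaneously.

Set $k=\lceil h/8\rceil$. After fewer than $k$ corruptions the truth is still a valid output. For any valid output $U$ and any $v$, some group agrees with both $U$ and the truth. In the tensor case, the error is therefore at most $2\alpha$. In the covariance case, for $\alpha\le1/3$, the output lies in
$$\mathcal B=\{U:\ (1-3\alpha)\Sigma\preceq U\preceq(1+3\alpha)\Sigma\}.$$
In both cases $m=O(d/\alpha^2)$ and $k=\Theta(d)$.

### 6.2 Proofs of the Corollaries

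*Proof of Corollary 1.6.* Apply Theorem 1.3 to the space of symmetric tensors, where $D\le d^r$. Then $\omega(D/k)=O(d^{(r-1)/2})$ and $m/k=O(1/\alpha^2)$. Rescale $\alpha$ by a constant. ∎

*Proof of Corollary 1.5.* Assume $\alpha\le1/200$. By Lemma 3.5, the dataset is good for $\mathcal B$ with probability at least $1-\beta/4$. For $A\succ0$, let $\|U\|_A=\|A^{-1/2}UA^{-1/2}\|_{\mathrm{op}}$. If $\Sigma\preceq A$, then $\|\Sigma\|_A\le1$, and $\mathcal B$ lies in the $\|\cdot\|_A$-ball of radius $3\alpha$ around $\Sigma$. So on one event the dataset is good for all of these norms, and we may choose the norm adaptively.

Start with $A=\kappa I$. Apply Theorem 4.1 in the norm $\|\cdot\|_A$, with the unit ball and accuracy $3\alpha$. Its output $U$ satisfies $\|U-\Sigma\|_A\le6\alpha+1/4\le0.28$. Hence $A'=U+0.28A$ satisfies
$$\Sigma\preceq A'\preceq\Sigma+0.56A.$$
Replace $A$ by $A'$, aborting if $A'$ is not positive definite. After $t$ rounds we have $\Sigma\preceq A\preceq\Sigma/0.44+0.56^t\kappa I$. After $O(\log2\kappa)$ rounds the upper bound is at most $3\Sigma$.

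Now fix $A$ and refine $O(\log(1/\alpha))$ more times, as in Section 5.2. This gives $\|\hat\Sigma-\Sigma\|_A\le9\alpha$, and so the relative error is at most $27\alpha$.

There are $J=O(\log(\kappa/\alpha))$ refinements in all. Each is run with failure probability $\beta/(2J)$ and has $\omega(\Gamma^2/k)=\widetilde O(\sqrt d)$. By Fact 3.3, $N=\widetilde O\big(\sqrt{dJ\log(1/\delta)}/\varepsilon\big)$ blocks suffice. Multiply by $m$ and rescale $\alpha$. ∎

## 7 A Matching Lower Bound

In this section the inner product is arbitrary. Suppose $|x|\le a\|x\|$ and $\|x\|\le b|x|$ for all $x$, and let $w=\mathbf E\|G\|$.

**Proposition 7.1.** Under the hypotheses of Theorem 1.4, there is a problem in the norm $\|\cdot\|$ that has an $(m,k,1)$-robust estimator and on which private estimation to error $A$ requires
$$n\ge c\,\frac m{kA\varepsilon}\cdot\frac D{a\,(w/\sqrt k+b)}.$$

Theorem 1.4 follows by substitution. For the Euclidean norm, take $a=b=1$ and $w\le\sqrt D$. For the spectral norm with the Frobenius inner product, take $a=\sqrt d$, $b=1$ and $w\le2\sqrt d$.

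*Proof.* Let
$$p=\frac{1000k}m,\qquad\sigma=\frac1{400\,(w/\sqrt k+40b)}.$$
For $\theta\in\mathbb R^D$, a sample from $P_\theta$ equals $\theta+\sigma G$ with probability $p$, and equals a blank symbol otherwise.

*The robust estimator.* By Chebyshev's inequality, with probability at least $0.996$ the number of non-blank samples among $m$ lies in $[500k,1500k]$. Chevet's inequality [Gor85] states that for independent standard Gaussians $G_1,\dots,G_t$,
$$\mathbf E\sup_{\|z\|_*\le1}\Big(\sum_{i\le t}\langle z,G_i\rangle^2\Big)^{1/2}\le w+b\sqrt t.$$
Take $t=1500k$. By Markov's inequality, with probability at least $0.995$ the supremum is at most $200(w+40b\sqrt k)=\sqrt k/(2\sigma)$. On these two events, for every $z$ in the dual ball, at most $k$ non-blank samples have $|\langle z,x-\theta\rangle|>1/2$.

The estimator returns any $\theta'$ such that, for every $z$ in the dual ball, at most $2k$ non-blank points have $|\langle z,x-\theta'\rangle|>1/2$. After fewer than $k$ corruptions, $\theta$ is a valid output. Suppose a valid output had $\|\theta'-\theta\|>1$, and let $z$ be a norming functional for $\theta'-\theta$. Every non-blank point would then be counted against $\theta$ or against $\theta'$. There would be at most $4k$ such points, whereas there are at least $499k$. So the estimator is $(m,k,1)$-robust.

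*Accuracy forces correlation.* Let $M$ be a private estimator with error at most $A$ with probability $0.9$, for every $\theta$. Put $R=10aA$ and $\nu=R/\sqrt D$, and draw $\theta=\nu Z$ with $Z$ standard Gaussian. Project the output $M$ onto the Euclidean ball of radius $2R$, and let $\theta^\circ$ be the projection of $\theta$ onto the same ball. Projection is a contraction, so
$$\mathbf E\big[\,|M-\theta^\circ|\ \big|\ \theta\,\big]\le aA+0.1\cdot4R=0.5R.$$
We have $\mathbf E|\theta|^2=R^2$ and $\mathbf E|\theta|^3\le(\mathbf E|\theta|^4)^{3/4}\le3^{3/4}R^3$. Also, $x\min\{x,2R\}\ge x^2-x^3/(8R)$ for all $x\ge0$. Hence $\mathbf E\langle\theta^\circ,\theta\rangle\ge0.7R^2$, and therefore
$$\mathbf E\langle M,\theta\rangle\ge0.7R^2-0.5R\,\mathbf E|\theta|\ge0.2R^2=0.2\nu^2D.$$

Let $\xi_i$ indicate that sample $i$ is non-blank, in which case $x_i=\nu Z+\sigma G_i$. Given $\xi$, the centered Gaussian vector $Z/\nu-\sum_i\xi_iG_i/\sigma$ is uncorrelated with every non-blank $x_i$. It is therefore independent of $M$, and so
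$$\sum_{i=1}^n\mathbf E\big[\xi_i\langle M,G_i\rangle\big]=\frac\sigma{\nu^2}\,\mathbf E\langle M,\theta\rangle\ge0.2\,\sigma D.\tag{7}$$

*Privacy limits correlation.* Condition on $\xi_i=1$. Let $M'$ be the projected output when $x_i$ is replaced by a blank. Put $V=\langle M,G_i\rangle$ and $V'=\langle M',G_i\rangle$. Since $M'$ is independent of $G_i$ and $|M'|\le2R$, we have $\mathbf EV'_+=\mathbf EV'_-\le R$.

Given $\theta$ and the data, both $|V|$ and $|V'|$ are at most $2R|G_i|$. Integrating the privacy inequality for the tails over this range, and then averaging, gives
$$\mathbf EV_+\le e^\varepsilon\,\mathbf EV'_++2R\delta\sqrt D,\qquad\mathbf EV_-\ge e^{-\varepsilon}\,\mathbf EV'_--2R\delta\sqrt D.$$
So $\mathbf EV\le(e^\varepsilon-e^{-\varepsilon})R+4R\delta\sqrt D\le7\varepsilon R$.

The left side of (7) is therefore at most $7np\varepsilon R$. Substituting the values of $p$, $R$ and $\sigma$ proves the proposition. ∎
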